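\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nc}[1]{\langle\!\langle #1 \rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
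\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cancellation for 2-knots and unknotted tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two 2-knots are stably equivalent if they become isotopic after connected sum with sufficiently many unknotted tori. We show that no fixed number of tori is enough. For every $k \ge 0$, we construct infinitely many smooth 2-knots in $S^4$ which are smoothly isotopic after adding $48k+2$ unknotted tori, but which are pairwise topologically inequivalent after adding $k$. The proof involves varying one relator in a presentation over a knot group with torsion, and detecting the change by an \'etale Chern class after passing to a characteristic quotient. As applications, we obtain infinitely many 2-knots with the same knot quandle and fundamental class, and infinitely many homotopy types of stably diffeomorphic homology $S^1 \times S^3$'s.
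\end{abstract}

\maketitle

\section{Introduction}

A \textit{surface-knot} is a closed connected oriented surface $F$ smoothly embedded in $S^4$, and a \textit{2-knot} is a surface-knot of genus zero. Let $T_g$ denote the unknotted surface of genus $g$. Two 2-knots $K$ and $K'$ are \textit{stably equivalent} if $K \# T_g$ and $K' \# T_g$ are smoothly isotopic for some $g \ge 0$. Every surface-knot can be unknotted by attaching 1-handles \cite{HK79} (see also \cite{BS16}), but the trivial handles used here preserve the knot group and the meridian. The cancellation problem asks how much of a 2-knot is forgotten on passing to its stable class. There are two basic questions.
\begin{enumerate}
\item[(Q1)] Is there a \textit{cancellation bound}, i.e. an integer $k$ such that $K \# T_k$ and $K' \# T_k$ are equivalent whenever the 2-knots $K$ and $K'$ are stably equivalent?
\item[(Q2)] Does each stable class contain only finitely many 2-knots?
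\end{enumerate}

To our knowledge, both have remained open, whether knots are compared smoothly or topologically. The closest statement is due to Tanaka \cite[Section 4.1]{Ta07}, who argues that a 2-knot and its Gluck reconstruction become equivalent after adding $T_2$. This concerns pairs of knots with the same exterior. The cancellation question for stably ribbon surfaces is the subject of \cite{Ka21}. Lower bounds on the number of handles needed to relate smoothly exotic surfaces are known from work of Guth \cite{Gu22}, Hayden--Kang--Mukherjee \cite{HKM23} and Auckly \cite{Au23}, but there either the surfaces have boundary or the ambient manifold is not $S^4$. The bounds of Miller--Powell for 2-knots \cite{MP19} come from Alexander modules, which agree for stably equivalent knots.

The corresponding questions for 2-complexes and closed 4-manifolds were settled recently. Following work of Metzler \cite{Me76}, Kreck--Schafer \cite{KS84} and Hambleton--Nicholson \cite{HaN24}, infinite stable classes were constructed by Hofmann--Nicholson \cite{HoN26}, and Nicholson showed that there is no cancellation bound \cite{Ni26}. These examples do not transfer directly to 2-knots, whose exteriors have the homology of a circle. Indeed, the 2-complex associated to a ribbon 2-knot lies in a contractible 2-complex \cite{Ho85}, and so should be aspherical according to Whitehead's conjecture.

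The purpose of this article is to answer (Q1) and (Q2) in the negative.

\subsection{Main results}

We write $E(F)$ for the exterior of $F$. Our main result is as follows.

\begin{thmx} \label{thm:A}
Let $k \ge 0$. There is an infinite family of smooth $2$-knots $K_n \subseteq S^4$ such that, for any two distinct members $K_m$ and $K_n$:
\begin{enumerate}[\normalfont (i)]
\item $K_m \# T_{48k+2}$ and $K_n \# T_{48k+2}$ are smoothly isotopic
\item $(S^4,K_m) \# (S^2 \times S^2)$ and $(S^4,K_n) \# (S^2 \times S^2)$ are diffeomorphic
\item the exteriors of $K_m \# T_k$ and $K_n \# T_k$ are not homotopy equivalent as pairs $(E,\partial E)$.
\end{enumerate}
In particular, no homeomorphism of $S^4$ carries $K_m \# T_k$ to $K_n \# T_k$.
\end{thmx}

\begin{remark}
(a) When $k=0$, this gives a single surface-knot of genus two which can be written as $K \# T_2$ for infinitely many inequivalent 2-knots $K$.

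(b) By (ii), one external stabilisation can do the work of arbitrarily many internal stabilisations, even for spheres in $S^4$ and even in the topological category.
\end{remark}

The knots are obtained by surgery on a sequence of loops $r_n$ in the exterior of a fixed knot in $S^1 \times S^3$. These loops have the same normal closure, for a reason which depends on an involution in the group of the 3-twist-spun trefoil. The knot group has a characteristic quotient $G$ on which it induces only finitely many outer automorphisms, and we represent $G$ over the coordinate ring $R$ of $\GL_j$ over $\F_7$. Comparing $r_m$ with $r_n$ gives a class in $K_1(R)$. Adding $k$ tori makes this class ambiguous by matrices of size at most $2k$, and these are invisible to the $j$th Chern class when $j>2k$.

Several of the ingredients have precedents. The class in $K_1(R)$ is a form of Metzler's bias \cite{Me76}, which was placed in $K_1$ by Lustig \cite{Lu91} and adapted to 4-manifolds in \cite{KS84,HaN24}. Our relators are comparable to those of \cite{HoN26}, where part of a relator is conjugated by powers of an element and the effect is measured by a determinant divided by its conjugate. The module $\cN$ of Section \ref{section:prelim} is a non-unitary version of the invariant in \cite[Section 1.2]{Ni26}. Characteristic quotients are used to control automorphisms in a cancellation problem in \cite[Section 3]{Ni20}, and the use of the \'etale cohomology of $\GL_j$ in such problems goes back to Raynaud \cite{Ra68}. Gluing along circles to produce 2-knots with torsion in their groups is a technique of Gonz\'alez-Acu\~na--Montesinos \cite{GM78} and Plotnick--Suciu \cite{PS85}.

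Our construction always uses at least two tori, and we leave the following open.

\begin{problem}
Do there exist $2$-knots $K$, $K'$ whose exteriors are not homotopy equivalent as pairs, but for which $K \# T_1$ and $K' \# T_1$ are isotopic?
\end{problem}

\subsection{Applications to closed 4-manifolds}

Let $M(K) = E(K) \cup (S^1 \times D^3)$ be the result of surgery on a 2-knot $K$. The argument which proves Theorem \ref{thm:A} also distinguishes infinitely many of the $M(K_n)$.

\begin{thmx} \label{thm:B}
There are infinitely many closed smooth $4$-manifolds with the integral homology of $S^1 \times S^3$ which are pairwise not homotopy equivalent, but which are all diffeomorphic after connected sum with one copy of $S^2 \times S^2$.
\end{thmx}

For comparison, the manifolds in the infinite family of \cite[Theorem A]{HoN26} have second Betti number twelve.

\subsection{Applications to knot quandles}

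A surface-knot $F$ has a knot quandle $Q(F)$ and a fundamental class $[F] \in H_3^Q(Q(F))$, and these determine all of its quandle cocycle invariants. Arbitrarily large finite families of inequivalent 2-knots with the same quandle are given in \cite{Ta07,In18,Ja26}, and pairs with the same quandle and fundamental class are given in \cite{Ta07}. We show that these invariants do not even determine a surface-knot up to finite ambiguity.

\begin{corx} \label{cor:C}
For every $g \ge 0$, there are infinitely many topologically inequivalent surface-knots of genus $g$ whose knot quandles are isomorphic by isomorphisms preserving the fundamental class.
\end{corx}

\subsection{Organisation}

Section \ref{section:prelim} describes the operations on knots that we need, and their effect on intersection forms. In Section \ref{section:construction}, we construct the knots and prove parts (i) and (ii) of Theorem \ref{thm:A}. In Section \ref{section:aut}, we deal with automorphisms of the knot group. Section \ref{section:reps} contains the representations and the main calculation in the relation module, and Section \ref{section:torsion} relates the torsion of a self-equivalence to its action on the intersection form. The proofs of Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:C} are completed in Section \ref{section:proof}.

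\section{Satellites, handles and intersection forms} \label{section:prelim}

All 4-manifolds are smooth, compact, connected and oriented. Let $\Omega_r$ be the connected sum of $r$ copies of $S^1 \times S^3$, equipped with a spin structure, so that $\Omega_0=S^4$. For a closed connected oriented surface $F \subseteq \Omega_r$, write $\pi F = \pi_1(E(F))$. Since $F$ is null-homologous, its meridians have infinite order in $\pi F$.

Homotopic finite collections of loops in a 4-manifold are isotopic. In a spin 4-manifold, we always give a loop the framing for which the spin structure extends over the surgery. Hence a conjugacy class in $\pi F$ determines a framed loop in $E(F)$ up to isotopy. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Satellites and handles}

Let $F \subseteq \Omega_r$ be a surface, let $\gamma \subseteq E(F)$ be a loop which is null-homotopic in $\Omega_r$, and let $J \subseteq \Omega_{r'}$ be a sphere with meridian $\mu$. Remove a neighbourhood $S^1 \times D^3$ of $\gamma$ and glue in $E(J)$, matching $\gamma$ with $\mu$. The exterior of $\gamma$ in $\Omega_r$ is $\Omega_r \# (D^2 \times S^2)$, and so the new ambient manifold is $\Omega_{r+r'}$. The image of $F$ is the \textit{satellite} $F(\gamma,J)$. If $\gamma$ has infinite order in $\pi F$, then
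\[ \pi F(\gamma,J) = \pi F *_{\gamma=\mu} \pi J. \]

We will use two facts on attaching an oriented 1-handle to $F$ \cite{HK79,Bo88}. Let $t$ be a meridian and suppose that the core of the handle, closed up along $F$, represents $w \in \pi F$. Then the new surface has group $\pi F/\nc{[t,w]}$ and, if $w=1$, it is isotopic to $F \# T_1$. In particular, for any meridian $t'=hth^{-1}$, the relation $[t',w]=1$ can be imposed by one handle, with core $h^{-1}wh$.

\subsection{Intersection forms}

Let $X$ be a 4-manifold with fundamental group $\pi$ and let $\lambda : \pi_2(X) \times \pi_2(X) \to \Z\pi$ be its equivariant intersection form, so that $\lambda(ga,hb)=g\lambda(a,b)h^{-1}$ and $\lambda(b,a) = \overline{\lambda(a,b)}$. Let $R$ be a commutative $\F_7$-algebra and let $\pi$ act on $V=R^N$ through a representation $\rho$. For $a \in \pi_2(X)$ and $v \in V$, define
\[ \{a,v\} \in \Hom_{\Z\pi}(\pi_2(X),V), \qquad \{a,v\}(b) = \lambda(b,a)v. \]
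This is the image of the class $a \otimes v$ under the composite
\begin{equation} \label{eq:kappa}
\kappa : H_2(X;V) \cong H^2(X,\partial X;V) \to H^2(X;V) \to \Hom_{\Z\pi}(\pi_2(X),V).
\end{equation}
Let $\cN(X) = \cN(X;V)$ be the $R$-module spanned by the $\{a,v\}$. Thus $\cN(X)=0$ if and only if $\rho$ vanishes on all values of $\lambda$. Also $\cN(X \# (S^2 \times S^2)) = \cN(X) \oplus V^2$.

\begin{lemma} \label{lemma:N}
In the following, $V$ is restricted to subgroups as necessary.
\begin{enumerate}[\normalfont (i)]
\item If $K$ is a fibred $2$-knot, then $\cN(E(K))=0$.
\item Let $K$, $J$ be $2$-knots and let $\gamma \in \pi K$ have infinite order. If $\cN(E(K))=0$ and $\cN(E(J))=0$, then $\cN(E(K(\gamma,J)))=0$.
\item Let $K$ be a $2$-knot with meridian $t$ and $\cN(E(K))=0$. If $\rho(t)$ is the permutation matrix of a transposition, then $\cN(E(K \# T_k))$ is a free $R$-module of rank at most $2k$.
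\end{enumerate}
\end{lemma}

\begin{proof}
(i) The universal cover of $E(K)$ is the product of a 3-manifold with $\R$, and so $\lambda=0$.

(ii) The exterior is the union of two pieces along $S^1 \times S^2$. Their fundamental groups $\pi K$ and $\pi J$ inject into $\pi$, and $H_1(S^1 \times S^2;\Z\pi)=0$ since $\gamma$ has infinite order. By the Mayer--Vietoris sequence, $\pi_2$ is generated by spheres in the two pieces. Spheres in different pieces are disjoint, and the intersections of spheres in the same piece can be computed in $E(K)$ or $E(J)$.

(iii) We have $E(K \# T_k) = E(K) \cup_{S^1 \times D^2} E(T_k)$, and $E(T_k)$ is homotopy equivalent to the wedge of a circle and $2k$ copies of $S^2$ (see, for example, the handle decomposition in \cite[Section 6.2]{GS99}). As in (ii), $\pi_2$ is generated by spheres in $E(K)$ and by spheres $a_1,\dots,a_{2k}$ in $E(T_k)$. Evaluation on the $a_i$ therefore identifies $\cN(E(K \# T_k))$ with the image of the block matrix $(\rho(\lambda(a_i,a_l)))_{i,l}$. Intersection numbers in $S^4$ vanish, and so $\lambda(a_i,a_l) \in (t-1)\Z[t^{\pm1}]$. Hence this matrix has entries in $\F_7$ and rank at most $2k$.
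\end{proof}

Finally, suppose that $X$ is obtained from $X_0$ by surgery on loops $\ell_1,\dots,\ell_p$, with belt spheres $S_1,\dots,S_p$. Let $X^\circ \subseteq X_0$ be the exterior of the loops, so that $H_1(X^\circ;\Z\pi)$ is the relation module $\Ker(\pi_1(X_0) \to \pi)^{\ab}$. In the exact sequence
\[ \pi_2(X) \to H_2(X,X^\circ;\Z\pi) = (\Z\pi)^p \to H_1(X^\circ;\Z\pi), \]
the first map is given by intersection with the $S_i$, suitably based and oriented, and the second sends the standard basis to the $\ell_i$. This gives
\begin{equation} \label{eq:identity}
\textstyle \sum_i \lambda(b,S_i)\,\ell_i = 0 \in \Ker(\pi_1(X_0) \to \pi)^{\ab} \quad \text{for all } b \in \pi_2(X).
\end{equation}

\section{Construction of the knots} \label{section:construction}

Recall that twist-spun knots are fibred, with fibre a punctured cyclic branched cover \cite{Ze65}. For $q$ odd, let $J^{(q)}$ be the 2-twist spin of the $(2,q)$ torus knot. Its group is $C_q \rtimes \Z$, where the meridian acts by inversion. Let $J$ be the 3-twist-spun trefoil. Then $M(J)$ fibres over $S^1$ with fibre $S^3/Q_8$, and
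\[ B = \pi J = Q_8 \rtimes \langle \mu \rangle \]
where $\mu$ is a meridian, $\mu^3$ is central and $B/\langle \mu^3 \rangle$ has order 24. As a quotient of the trefoil group, $B$ is generated by two conjugates of $\mu$. Let $c \in Q_8$ be the element of order two.

\subsection{A family of presentations}

View $J$ as a knot in a ball in $\Omega_4$. Its group is then $B * F(y,z,\alpha,\beta)$, where the second factor is free. Put
\[ x = cycy^{-1}, \qquad s = [\alpha,\beta], \]
and note that $cxc=x^{-1}$. For $n \in \Z$, define
\begin{gather*}
q_1 = xzx^{-1}z^{-2}, \qquad q_2 = x\alpha x^{-1}(\alpha\beta)^{-1}, \qquad q_3 = x\beta x^{-1}(\beta\alpha\beta)^{-1}, \\
r_n = y^{-1}x^{10}\cdot s^n z^7 s^{-n}.
\end{gather*}

If $x$ is treated as a generator, then $\Gamma = \langle x,\alpha,\beta \mid q_2,q_3 \rangle$ is the usual fibred presentation of the figure-eight knot group, with meridian $x$ and longitude $s$. In particular, $q_2$ and $q_3$ imply that $[x,s]=1$, as can also be checked directly. Define
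\begin{gather*}
D = \langle x,c \mid x^{21},\, c^2,\, cxc=x^{-1} \rangle, \qquad P = \langle x,z \mid x^{21},\, z^7,\, xzx^{-1}=z^2 \rangle, \\
\bar\Gamma = \Gamma/\nc{x^{21}},
\end{gather*}
and let $H$ be the amalgam of these three groups over their common subgroup $\langle x \rangle \cong C_{21}$.

\begin{lemma} \label{lemma:closure}
For every $n$, we have $\nc{q_1,q_2,q_3,r_n} = \nc{q_1,q_2,q_3,y^{-1}x^{10},z^7}$. The quotient of $B * F(y,z,\alpha,\beta)$ by this subgroup is $B *_{\langle c \rangle} H$.
\end{lemma}

\begin{proof}
Work modulo $q_1,q_2,q_3,r_n$. Let $b = s^nz^7s^{-n}$, $b'=cbc$ and $a=x^{-1}bx$. Since $s$ commutes with $x$, we have $xbx^{-1}=b^2$ and hence
\[ b=a^2, \qquad xax^{-1}=a^2, \qquad x^{-1}b'x=(b')^2. \]
Substituting $y=x^{10}b$ into $x=cycy^{-1}$ gives $x^{21}=b'b^{-1}$. This element commutes with $x$, and so $(b')^2a^{-1}=b'a^{-2}$, i.e. $b'=a^{-1}$. It follows that $x^{-1}ax=a^2$, so that $a=xa^2x^{-1}=a^4$. Therefore $a^3=1$ and $x^{21}=a^{-3}=1$. Now $x$ inverts $a$ and has odd order, which forces $a=1$. Hence $z^7=1$ and $y=x^{10}$. The reverse inclusion is clear.

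After eliminating $y$, the equation $x=cycy^{-1}$ becomes $x=cx^{10}cx^{-10}$. Given $c^2=1$, this is equivalent to $cxc=x^{-1}$ and $x^{21}=1$. This identifies the quotient.
\end{proof}

In $\pi_1(\Omega_4)=F(y,z,\alpha,\beta)$ we have $x=1$, and so $q_1,q_2,q_3$ become $z^{-1}$, $\alpha\beta^{-1}\alpha^{-1}$, $\alpha^{-1}\beta^{-1}$. Perform surgery on $q_1,q_2,q_3,r_n$ in this order. At each stage, the loop is isotopic in the ambient manifold to the circle factor of an $S^1 \times S^3$ summand, and the surgery removes that summand. We therefore obtain a 2-knot $J_n$ in the standard $S^4$, with $\pi J_n = B *_{\langle c \rangle} H$.

\subsection{Three satellite operations}

From now on, fix $k \ge 0$ and let
\[ j = 3\max\{k,1\}, \qquad N=8j. \]
Note that $j>2k$ and $24 \mid N$. Choose a free action of $B/\langle \mu^3 \rangle$ on $\{1,\dots,N\}$, labelled so that $c$ interchanges $i$ and $i+4j$ for $1 \le i \le 4j$. Let $\sigma : B \to \mathrm{Sym}(N)$ be the resulting homomorphism.

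The first operation is designed so that the meridian acts as a transposition. If $k \ge 1$, let $J_*$ be the connected sum of $N-2$ copies of $J^{(3)}$. This is fibred and has group
\[ \Pi = \langle t,f_3,\dots,f_N \mid f_i^3,\ tf_it^{-1}=f_i^{-1} \rangle, \]
which is generated by the $N-1$ meridians $t$ and $f_itf_i^{-1}$. Put $\sigma(t)=(1\,2)$ and $\sigma(f_i)=(1\,2\,i)$. The permutation $\sigma(\mu)$ is a product of $N/3$ disjoint 3-cycles, and so is even. Hence there is $\gamma_0 \in \langle f_3,\dots,f_N \rangle$ with $\sigma(\gamma_0)=\sigma(\mu)$. It has infinite order, since the non-trivial torsion elements of $\Pi$ map to 3-cycles. If $k=0$, we instead let $J_*$ be the unknot, $\Pi=\langle t \rangle$, $\gamma_0=t$ and $\sigma(t)=\sigma(\mu)$.

In both cases, $\sigma$ is now defined on $\wh B = \Pi *_{\gamma_0=\mu} B$. The 2-knot $K_n^0 = J_*(\gamma_0,J_n)$ has meridian $t$ and group
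\[ G = \wh B *_{\langle c \rangle} H. \]

The other two operations will restrict the automorphisms of the knot group. Let $K_n^1 = K_n^0(t,J^{(5)})$, which has group $G_1 = G *_{\langle t \rangle} (C_5 \rtimes \langle t \rangle)$, and let $\epsilon$ generate $C_5$. Choose words $g_0=1,g_1,\dots,g_l$ in the elements of $\wh B$ and $x,z,\alpha,\beta$ which represent distinct elements of $[G,G]$ and which, together with $t$, generate $G$. Put
\[ \gamma = (g_0\epsilon g_0^{-1})(g_1\epsilon g_1^{-1}) \cdots (g_l\epsilon g_l^{-1}). \]
The kernel of the retraction $G_1 \to G$ is the free product of the groups $gC_5g^{-1}$, indexed by the cosets $g\langle t \rangle \in G/\langle t \rangle$. The cosets $g_i\langle t \rangle$ are distinct and $l \ge 1$, so $\gamma$ has infinite order. Define
\[ K_n = K_n^1(\gamma,J^{(11)}), \qquad G_2 = \pi K_n = G_1 *_{\langle \gamma \rangle} (C_{11} \rtimes \langle \gamma \rangle). \]
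The family in Theorem \ref{thm:A} will be an infinite subfamily of the $K_n$.

These operations take place along disjoint loops, and so the surgeries can be postponed. Let $L = J_*(\gamma_0,J)(t,J^{(5)})$, viewed as a knot in a ball in $\Omega_4$. Then $K_n$ is obtained from $L$ by the satellite operation along $\gamma$ and surgery on $q_1,q_2,q_3,r_n$. If we omit the last surgery, we obtain a knot
\[ L' \subseteq S^1 \times S^3 \]
which does not depend on $n$. By Lemma \ref{lemma:closure}, the $r_n$ all have the same normal closure in $\pi L'$, and we identify each $\pi K_n$ with the quotient $G_2$.

\subsection{Stabilisations}

\begin{prop} \label{prop:stable}
Parts {\normalfont (i)} and {\normalfont (ii)} of Theorem \ref{thm:A} hold for all $m,n \in \Z$.
\end{prop}

\begin{proof}
For (ii), perform surgery on both $r_m$ and $r_n$ in $E(L')$. After either surgery, the other loop is null-homotopic in the knot exterior. Since the framings are spin, the second surgery is a connected sum with $S^2 \times S^2$. The two possible orders give the two pairs in (ii).

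For (i), let $w = r_m^{-1}r_n = s^mz^{-7}s^{n-m}z^7s^{-n}$. This lies in $F(z,\alpha,\beta)$ and is trivial in $G_2$. Since $B$ is generated by two conjugates of $\mu=\gamma_0$, the element $c$ lies in a subgroup of $\wh B$ generated by two conjugates of $\Pi$. So $c$ is a word in $g$ meridians, where $g=2$ if $k=0$ and $g=2(N-1) \le 48k+2$ otherwise.

View $L$ first as a knot in $\Omega_3$, where the three summands correspond to $z,\alpha,\beta$. Attach $g$ handles to $L$ which make $w$ commute with these $g$ meridians, and call the resulting surface $F$. Now form $\Omega_4$ by removing two balls from $\Omega_3 \setminus F$ and identifying their boundaries. The group of $F \subseteq \Omega_4$ is $\pi_1(\Omega_3 \setminus F) * \langle y \rangle$, and in it we have $[c,w]=1$.

Dragging one of the balls around a loop in $\Omega_3 \setminus F$ gives a diffeomorphism $\eta$ of $\Omega_4$ which is the identity near $F$, and which induces $y \mapsto yw^{-1}$ and the identity on $\pi_1(\Omega_3 \setminus F)$. It can change the spin structure only along $y$. After composing, if necessary, with the twist on the 3-sphere dual to $y$, we can assume that it preserves the spin structure. Since $[c,w]=1$, we have
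\[ \eta_*(x) = cyw^{-1}cwy^{-1} = x. \]
Hence $\eta_*$ fixes $q_1,q_2,q_3$ and $\gamma$, and $\eta_*(r_m)=wr_m$ is conjugate to $r_mw=r_n$. So, up to isotopy in $E(F)$, the map $\eta$ carries the framed loops $\gamma,q_1,q_2,q_3,r_m$ to $\gamma,q_1,q_2,q_3,r_n$.

It follows that the two surfaces in $S^4$ obtained from $F$ using these collections are related by an orientation-preserving diffeomorphism. They are $K_m$ and $K_n$ with $g$ handles attached, whose cores are conjugates of $w=1 \in G_2$. That is, they are $K_m \# T_g$ and $K_n \# T_g$. Finally, an orientation-preserving diffeomorphism of $S^4$ is isotopic to one which is the identity on any given ball, and so the two surfaces are isotopic.
\end{proof}

\section{Characteristic quotients and the action of $\Aut(G_2)$} \label{section:aut}

Here and in the next section, we use the fact that the orbifold given by the figure-eight knot with cone angle $2\pi/p$ is hyperbolic for $p \ge 4$ (see \cite{HLM92}). Thus $\bar\Gamma$ acts properly on hyperbolic 3-space, and the preimage of the knot is a locally finite union of disjoint geodesics. In particular, every torsion element of $\bar\Gamma$ is conjugate to a power of $x$.

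\begin{prop} \label{prop:aut}
\begin{enumerate}[\normalfont (i)]
\item The kernel of $G_2 \to G$ is characteristic, and the induced map $\Aut(G_2) \to \Out(G)$ has finite image.
\item For every $\F_7G$-module $V$, the map $G_2 \to G$ induces isomorphisms on homology and cohomology with coefficients in $V$.
\item The normaliser of $\langle t \rangle$ in $G$ is contained in $\wh B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_1=\Ker(G_1 \to G)$ and $U_2=\Ker(G_2 \to G_1)$. Then $U_1$ is a free product of copies of $C_5$ indexed by $G/\langle t \rangle$, and $U_2$ is a free product of copies of $C_{11}$ indexed by $G_1/\langle \gamma \rangle$. Both are $\F_7$-acyclic, which gives (ii). For (iii), the Bass--Serre tree of $G=\wh B *_{\langle c \rangle} H$ has finite edge stabilisers. So $t$ fixes a unique vertex, and the stabiliser of this vertex is $\wh B$.

For (i), note that a torsion element of $G$ is conjugate into $\Pi$, $B$, $D$, $P$ or $\bar\Gamma$. Its order is therefore divisible only by the primes 2, 3 and 7. It follows that $U_1$ is the subgroup of $G_1$ generated by the elements of order 5, and that $U_2$ is the subgroup of $G_2$ generated by the elements of order 11. So an automorphism of $G_2$ induces automorphisms $\theta_1$ of $G_1$ and $\theta$ of $G$.

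The $U_2$-conjugacy classes of subgroups of order 11 form the transitive $G_1$-set $G_1/\langle \gamma \rangle$. Hence $\theta_1$ sends $\langle \gamma \rangle$ to a conjugate. It therefore suffices to show that the group $\mathcal{A}$ of automorphisms of $G_1$ which preserve $\langle \gamma \rangle$ has finite image in $\Aut(G)$.

The summands of $U_1^{\ab}=\bigoplus_{G/\langle t \rangle} C_5$ are the images of the subgroups of order 5. So each $\theta_1 \in \mathcal{A}$ permutes them, by a permutation $p$ of $G/\langle t \rangle$ such that $p(g\omega)=\theta(g)p(\omega)$. This permutation preserves the support $\{g_0\langle t \rangle,\dots,g_l\langle t \rangle\}$ of $\gamma$. A finite index subgroup of $\mathcal{A}$ fixes each of these cosets and acts trivially on $G^{\ab}\cong\Z$. For an element of this subgroup, we have $\theta(t) \in \langle t \rangle$ and $\theta(g_i) \in g_i\langle t \rangle$, since $g_0=1$. As $t$ generates $G^{\ab}$, this gives $\theta(t)=t$ and $\theta(g_i)=g_i$. Hence $\theta=\id$.
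\end{proof}

\section{Representations and the relation module} \label{section:reps}

Let $\Phi = \wh B * F(y,z,\alpha,\beta)$ and $\cR=\Ker(\Phi \to G)$. The goal of this section is to compare the classes of the $r_n$ in the relation module $\cR^{\ab}$.

\subsection{Admissible modules}

Let $V$ be an $\F_7G$-module on which $x^3$ acts trivially. Then $V=V_1 \oplus V_2 \oplus V_4$, where $V_i$ is the $i$-eigenspace of $x$. The element $s$ preserves each summand, and $c$ preserves $V_1$ and interchanges $V_2$ and $V_4$. Let $V^{\pm}=\{v \in V_1 : cv=\pm v\}$. We say that $V$ is \textit{admissible} if, in addition, $z$ acts trivially on $V$ and $\alpha$, $\beta$ act trivially on $V^-$.

If $V^c$ denotes the fixed space of $c$, then $V=(V_1+V^c) \oplus V_2$. With respect to this decomposition, define
\[ \Delta_n = \id \oplus (s^n|_{V_2}) : V \to V. \]

\begin{prop} \label{prop:relation}
Let $V$ be admissible and let $v,w_1,w_2,w_3 \in V$. Then there is a $\Z G$-homomorphism $\varphi : \cR^{\ab} \to V$ such that $\varphi(q_i)=w_i$ for $i=1,2,3$ and $\varphi(r_n)=\Delta_nv$ for all $n$.
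\end{prop}

\begin{proof}
Write $v=v'+v''$ with $v' \in V_1+V^c$ and $v'' \in V_2$. It suffices to arrange that
\[ \varphi(q_i)=w_i, \qquad \varphi(y^{-1}x^{10})=v', \qquad \varphi(z^7)=v''. \]
We will construct an extension $1 \to V \to \wt G \to G \to 1$, inducing the given action on $V$, and a lift $\Phi \to \wt G$. The restriction of the lift to $\cR$ then gives $\varphi$. The group $\wt G$ will be the amalgam of $V \rtimes \wh B$ with extensions of $D$, $P$ and $\bar\Gamma$ by $V$. Each of these three extensions will contain a lift $\wt x$ of $x$, with the same value of $\wt x^{21} \in V$, and the first will contain a lift of $c$ of order two which inverts $\wt x$. These lifts specify the amalgamations. By additivity, we can treat the following two cases separately.

\smallskip
\textit{Case 1: $v''=w_1=w_2=w_3=0$.} Let $w_0=(1-c)v'$, which lies in $V^-$. The groups $D$, $P$, $\bar\Gamma$ are the quotients of $D_\infty$, $C_7 \rtimes \Z$, $\Gamma$ by the normal closure of $x^{21}$. In each case, there is an equivariant homomorphism from this normal closure to $V$ with $x^{21} \mapsto w_0$. For $D_\infty$, this holds since $xw_0=w_0$ and $cw_0=-w_0$. The other two groups fix $w_0$, by admissibility, and we can use their retractions onto $\langle x \rangle \cong \Z$.

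Pushing out along these homomorphisms gives extensions by $V$, together with lifts of the generators for which $\wt x^{21}=w_0$ and all the other defining relations hold. Put $\wt y=\wt x^{10}(v')^{-1}$. Then
\[ c\wt yc\wt y^{-1} = \wt x^{-10}\,w_0\,\wt x^{-10} = \wt x. \]
So the resulting map $\Phi \to \wt G$ sends the word $x$ to $\wt x$. It sends $y^{-1}x^{10}$ to $v'$, and is trivial on $z^7$ and the $q_i$.

\smallskip
\textit{Case 2: $v'=0$.} We will have $\wt x^{21}=1$ and $\wt y=\wt x^{10}$, so that the word $x$ again maps to $\wt x$. Over $D$, take the split extension.

Over $P$, let $A$ be the abelian group generated by $V$ and $\wt z$ subject to $7\wt z=v''$. Extend the action of $x$ on $V$ by $\wt z \mapsto 2\wt z+w_1$, which is well-defined since $xv''=2v''$. Then
\[ \textstyle x^{21}\cdot\wt z = 2^{21}\wt z + \sum_{i=0}^{20} 2^{20-i}x^iw_1 = \wt z. \]
Here we used that $49\wt z=0$, that $2^{21} \equiv 1 \bmod 49$, and that each term of the sum occurs seven times. So $A \rtimes C_{21}$ is an extension of $P$ in which $q_1 \mapsto w_1$ and $z^7 \mapsto v''$.

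Over $\bar\Gamma$, begin with $\wt\Gamma=(V \rtimes F(\alpha,\beta)) \rtimes \langle \wt x \rangle$, where $\wt x$ has infinite order, acts on $V$ as $x$, and sends $\alpha \mapsto w_2\alpha\beta$ and $\beta \mapsto w_3\beta\alpha\beta$. This is an extension of $\Gamma$ in which $q_2 \mapsto w_2$ and $q_3 \mapsto w_3$. We claim that the normal closure of $\wt x^{21}$ meets $V$ trivially. The quotient by it is then the required extension of $\bar\Gamma$.

The group $\cM=\Ker(\Gamma \to \bar\Gamma)$ is the fundamental group of the complement of a locally finite family of disjoint geodesics in hyperbolic space. The distance from a generic point has a single critical point on each geodesic, and so this complement is built from a ball by adding one 1-handle for each geodesic. Hence $\cM$ is free, with one meridian of each geodesic as a basis. This basis has the form $\{x_i^{21}\}$, where the $x_i$ are conjugates of $x$ in $\Gamma$ and every conjugate of $x$ is $\cM$-conjugate to some $x_i$.

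If $x'$ is a conjugate of $x$, then $1+x'+\dots+(x')^{20}$ acts as zero on $V$. So all lifts of $x'$ to $\wt\Gamma$ have the same 21st power. Let $\wt\cM$ be generated by the 21st powers of lifts $\wt x_i$ of the $x_i$. Since the $x_i^{21}$ are a free basis, $\wt\cM$ maps isomorphically to $\cM$. Any conjugate of $\wt x^{21}$ is the 21st power of a lift of some $hx_ih^{-1}$ with $h \in \cM$, and so equals $\wt h\wt x_i^{21}\wt h^{-1}$ where $\wt h \in \wt\cM$ lifts $h$. Hence the normal closure of $\wt x^{21}$ lies in $\wt\cM$, which proves the claim.
\end{proof}

\begin{corollary} \label{cor:N=0}
Let $R$ be a commutative $\F_7$-algebra and let $G$ act on $V=R^N$. If $V$ and its dual $V^*=\Hom_R(V,R)$ are admissible, then $\cN(E(K_n);V)=0$ for all $n$.
\end{corollary}

\begin{proof}
By Lemma \ref{lemma:N} (i) and (ii), it suffices to prove this for $E(J_n)$, and hence for $X=M(J_n)$. This is obtained from $X_0=M(J) \# \Omega_4$ by surgery on $q_1,q_2,q_3,r_n$. Let $S_1,\dots,S_4$ be the belt spheres and let $X^\circ$ be the exterior of the four loops.

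By Proposition \ref{prop:relation}, a homomorphism $\cR^{\ab} \to V$ can take arbitrary values on these loops. So \eqref{eq:identity} shows that $\lambda(b,S_i)$ acts as zero on $V$ for all $b \in \pi_2(X)$. The same argument for $V^*$ shows that $\lambda(S_i,b)$ acts as zero on $V$.

Now $\pi_2(X_0)=0$, and $H_2(\pi_1(X_0);V)=H_2(B;V)=0$ since $B=Q_8 \rtimes \Z$ and 2 is invertible in $R$. Hence $H_2(X_0;V)=0$, and so $H_2(X^\circ;V)$ is generated by classes of the form $S_i \otimes v_i$. Let $a \in \pi_2(X)$ and $v \in V$. The image of $a \otimes v$ in $H_2(X,X^\circ;V)=V^4$ is $(\lambda(S_i,a)v)_i=0$. Therefore $a \otimes v=\sum_i S_i \otimes v_i$ in $H_2(X;V)$ for some $v_i \in V$. Applying $\kappa$ gives $\lambda(b,a)v=\sum_i\lambda(b,S_i)v_i=0$ for all $b$.
\end{proof}

\subsection{Two representations}

For a commutative ring $\Lambda$, let $R_\Lambda=\Lambda[\GL_j]$ be the coordinate ring of $\GL_j$ over $\Lambda$ and let $u \in \GL_j(R_\Lambda)$ be the tautological matrix. From now on, $R=R_{\F_7}$.

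The first three rows of the following table define $4 \times 4$ matrices $\mathsf{X},\mathsf{A},\mathsf{B}$ over $\Z[u^{\pm1}]$ by listing the images of a basis. The other rows follow by multiplying out.
\[
\begin{array}{c|cccc}
 & e_0 & e_1 & e_2 & e_3 \\ \hline
\mathsf{X} & e_0 & e_2 & e_3 & e_1 \\
\mathsf{A} & e_1 & ue_0 & u^{-1}e_3 & e_2 \\
\mathsf{B} & e_3 & ue_2 & e_1 & u^{-1}e_0 \\ \hline
\mathsf{X}\mathsf{A}\mathsf{X}^{-1}=\mathsf{A}\mathsf{B} & e_2 & e_3 & ue_0 & u^{-1}e_1 \\
\mathsf{X}\mathsf{B}\mathsf{X}^{-1}=\mathsf{B}\mathsf{A}\mathsf{B} & e_1 & u^{-1}e_0 & ue_3 & e_2 \\
\mathsf{S}=[\mathsf{A},\mathsf{B}] & u^3e_0 & u^{-1}e_1 & u^{-1}e_2 & u^{-1}e_3
\end{array}
\]
We view these as block matrices acting on $W=(R_\Lambda^j)^4$, and put $V=W \oplus W=R_\Lambda^N$.

Let $\zeta \in \Lambda$ satisfy $\zeta^3=1$, and let $U \in \GL_N(\Lambda)$ commute with $\zeta\mathsf{X} \oplus (\zeta\mathsf{X})^{-1}$. Let $\wh B$ act on $V$ by the permutation matrices given by $\sigma$, so that $c$ interchanges the two copies of $W$, and put
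\[ x \mapsto \zeta\mathsf{X} \oplus (\zeta\mathsf{X})^{-1}, \quad z \mapsto 1, \quad \alpha \mapsto U(\mathsf{A} \oplus 1)U^{-1}, \quad \beta \mapsto U(\mathsf{B} \oplus 1)U^{-1}. \]
The relations of $D$, $P$ and $\bar\Gamma$ hold, and so this defines a representation
\[ \rho_{\zeta,U} : G \to \GL_N(R_\Lambda). \]

Now take $\Lambda=\F_7$ and $\zeta \in \{1,2\}$. Then $W=W_1 \oplus W'$, where $W_1$ and $W'$ are the kernel and image of $\zeta\mathsf{X}-1$. We have $V_1=W_1 \oplus W_1$ and $V_2 \oplus V_4=W' \oplus W'$. Let $U_\zeta$ be the identity on $V_2 \oplus V_4$, and be given on $V_1$ by $(w,w') \mapsto (w+w',w-w')$. Define $\rho_\zeta=\rho_{\zeta,U_\zeta}$.

\begin{lemma} \label{lemma:admissible}
For both $\rho_1$ and $\rho_2$, the modules $V$ and $V^*$ are admissible.
\end{lemma}

\begin{proof}
Clearly $x^3$ and $z$ act trivially. The elements $\alpha$, $\beta$ act trivially on $V^-=U_\zeta(0 \oplus W_1)$. They also preserve its complement $V^+ \oplus V_2 \oplus V_4=U_\zeta(W \oplus W')$. Since $(V^*)^-$ is the annihilator of this complement, they act trivially on $(V^*)^-$.
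\end{proof}

\section{Chern classes and the torsion of a self-equivalence} \label{section:torsion}

We first recall the \'etale cohomology of the general linear group (see \cite{Ra68}, and \cite{So79} for the relation to Chern classes). There are primitive classes $\xi_i \in H^{2i-1}(\GL_r;\Q_2(i))$ for $1 \le i \le r$, defined over $\Z[\frac12]$, such that the cohomology of each geometric fibre is the exterior algebra on the $\xi_i$. Over any noetherian $\Z[\frac12]$-scheme, the higher direct images of $\Q_2$ commute with base change and are, up to Tate twists, freely generated by the square-free monomials in the $\xi_i$. Restriction to $\GL_{r-1}$ sends $\xi_i$ to $\xi_i$ for $i<r$, and sends $\xi_r$ to zero.

\begin{lemma} \label{lemma:degree}
For each field $\F$ of characteristic not two, there is a homomorphism $\deg : K_1(R_{\F}) \to \Q_2$ with the following properties.
\begin{enumerate}[\normalfont (i)]
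\item $\deg(u)=1$.
\item $\deg(M)=0$ for all $M \in \GL_r(R_{\F})$ with $r<j$.
\item Let $\Lambda$ be a finitely generated $\Z[\frac12]$-algebra with connected spectrum and let $\xi \in K_1(R_\Lambda)$. Then the image of $\xi$ in $K_1(R_{\F})$ has the same degree for all fields $\F$ and all homomorphisms $\Lambda \to \F$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix $M \in \GL_r(R_{\F})$ is a morphism $\GL_j \to \GL_r$. Stabilise so that $r \ge j$, pass to an algebraic closure, and let $\deg(M)$ be the coefficient of $\xi_j$ when $M^*\xi_j$ is written in the monomial basis. This is independent of the stabilisation, and is additive since $\xi_j$ is primitive. So it factors through $K_1$. Part (i) is immediate, and (ii) holds since $\xi_j$ vanishes on $\GL_{j-1}$. In (iii), the coefficient is a section of the constant sheaf $\Q_2$ on $\operatorname{Spec}\Lambda$.
\end{proof}

The next lemma says that $\rho_1$ and $\rho_2$ give the same degree to every class defined over $\Z G$, but different degrees to the action of $s$ on $V_2 \oplus V_4$.

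\begin{lemma} \label{lemma:compare}
\begin{enumerate}[\normalfont (i)]
\item For all $\tau \in K_1(\Z G)$, we have $\deg((\rho_1)_*\tau)=\deg((\rho_2)_*\tau)$.
\item Let $d_\zeta$ be the degree of $\rho_\zeta(s)$ restricted to $V_2 \oplus V_4$. Then $d_1=-2$ and $d_2=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For fixed $\zeta \in \{1,2\}$, the centraliser of $\zeta\mathsf{X} \oplus (\zeta\mathsf{X})^{-1}$ in $\GL_N$ is an open subscheme of an affine space over $\F_7$, and so is connected. By Lemma \ref{lemma:degree} (iii), applied to its coordinate ring, we can replace $\rho_\zeta$ by $\rho_{\zeta,1}$. Both $\rho_{1,1}$ and $\rho_{2,1}$ are specialisations of $\rho_{\zeta,1}$ over $\Lambda=\Z[\frac12][\zeta]/(\zeta^3-1)$. The two irreducible components of $\operatorname{Spec}\Lambda$ meet over the prime 3, and so Lemma \ref{lemma:degree} (iii) applies again.

(ii) Since $\deg(\mathsf{S})=0$, we have $d_\zeta=\deg(\mathsf{S}|_{W'})=-\deg(\mathsf{S}|_{W_1})$. If $\zeta=1$, then $W_1$ is spanned by the blocks $e_0$ and $e_1+e_2+e_3$, on which $\mathsf{S}$ acts as $u^3$ and $u^{-1}$. If $\zeta=2$, then $W_1$ is a single block in the span of $e_1,e_2,e_3$, on which $\mathsf{S}$ acts as $u^{-1}$.
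\end{proof}

Since $R$ is regular, an automorphism of any finitely generated $R$-module has a class in $K_1(R)$, which is additive for compositions and for short exact sequences \cite[Chapter VIII]{Ba68}. Moreover, the torsion of a chain self-equivalence of a finite free $R$-complex is the alternating sum of the classes of the automorphisms it induces on homology \cite{Ge67}.

\begin{prop} \label{prop:torsion}
Let $Z$ be a $4$-manifold with $\pi_1(Z)=G_2$. Suppose that $\partial Z$ is either empty, or is connected and its fundamental group has image $\langle t \rangle$ in $G$. Let $\psi$ be a degree one self-homotopy equivalence of $(Z,\partial Z)$, together with a base path for which it induces the identity on $G$. Let $\tau \in K_1(\Z G)$ be the torsion of the induced self-equivalence of $C_*(Z;\Z G)$. Then, for $\zeta \in \{1,2\}$ and $V$ the module given by $\rho_\zeta$, we have
\[ \deg((\rho_\zeta)_*\tau)=\deg(\psi_* : \cN(Z;V) \to \cN(Z;V)). \]
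\end{prop}

\begin{proof}
Let $\psi$ act on cohomology by $(\psi^*)^{-1}$, so that duality and the maps in \eqref{eq:kappa} are equivariant. All coefficients are in $V$. An automorphism of finite order has degree zero, and so any subquotient on which $\psi$ has finite order can be discarded.

By Proposition \ref{prop:aut} (ii), $\psi$ acts trivially on $H_*(G_2)$ and $H^*(G_2)$. We claim that it has finite order on $H^*(\partial Z)$. The boundary components of the $G$-cover of $Z$ are indexed by $G/\langle t \rangle$, and the equivariant lift of $\psi$ moves the base component by some $g$ which normalises $\langle t \rangle$. By Proposition \ref{prop:aut} (iii), both $\rho_\zeta(t)$ and $\rho_\zeta(g)$ are permutation matrices. So the local system on $\partial Z$, and the map of local systems induced by $\psi$, are defined over $\F_7$. The action on $H^*(\partial Z)$ is therefore extended from an automorphism of a finite-dimensional $\F_7$-vector space, which proves the claim.

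For $i \le 1$, we have $H_i(Z)=H_i(G_2)$, and $H_{4-i}(Z) \cong H^i(Z,\partial Z)$ is built from subquotients of $H^{i-1}(\partial Z)$ and $H^i(G_2)$. So only $H_2(Z)$ contributes to the degree. Let $\Sigma \subseteq H_2(Z)$ be the image of $\pi_2(Z) \otimes V$. Then $H_2(Z)/\Sigma \cong H_2(G_2)$ and $\kappa(\Sigma)=\cN(Z)$. The kernel of $H^2(Z) \to \Hom_{\Z G_2}(\pi_2(Z),V)$ is $H^2(G_2)$, and so $\Ker(\kappa)$ is built from subquotients of $H^1(\partial Z)$ and $H^2(G_2)$. After discarding these, only $\cN(Z)$ remains.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}} \label{section:proof}

We will treat the two theorems together. Let $X_n=E(K_n \# T_k)$ for all $n$, or let $X_n=M(K_n)$ for all $n$. In both cases, $X_n$ is obtained by surgery on $r_n$ in a fixed manifold $Y$ with $\pi_1(Y)=\pi L'$, namely $E(L' \# T_k)$ or $E(L') \cup (S^1 \times D^3)$. This identifies $\pi_1(X_n)$ with $G_2$.

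\begin{thm} \label{thm:polarised}
Suppose that $h : (X_m,\partial X_m) \to (X_n,\partial X_n)$ is a degree one homotopy equivalence which induces the trivial element of $\Out(G)$. Then $m=n$.
\end{thm}

\begin{proof}
Suppose that $m \ne n$. Let $Z$ be obtained from $Y$ by surgery on both $r_m$ and $r_n$, with belt spheres $S_m$ and $S_n$. As in the proof of Proposition \ref{prop:stable}, we have
\[ Z \cong X_m \# (S^2 \times S^2) \qquad \text{and} \qquad Z \cong X_n \# (S^2 \times S^2), \]
where $\{\mathrm{pt}\} \times S^2$ is $S_n$ in the first decomposition and $S_m$ in the second. Both are compatible with the identifications of the fundamental groups with $G_2$.

By Hopf's theorem (see \cite{Ep66}), we can homotope $h$ to be a homeomorphism over a ball. Then $\psi=h \# \id : Z \to Z$ induces $h_* \oplus \id$ on the homology of the universal covers, and so is a degree one self-equivalence of $(Z,\partial Z)$. Choose a base path for which $\psi$ induces the identity on $G$, and let $\tau \in K_1(\Z G)$ be its torsion. We have $\psi_*(S_n)=gS_m$ for some $g \in G_2$.

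Fix $\zeta \in \{1,2\}$ and let $V$ be given by $\rho_\zeta$. We will compute the degree of the action of $\psi$ on $\cN=\cN(Z;V)$, which is given by $f \mapsto f \circ \psi_*^{-1}$ and sends $\{a,v\}$ to $\{\psi_*a,v\}$.

Killing $C_5$ and $C_{11}$ gives a map $\pi L' \to \Phi/\nc{q_1,q_2,q_3}$ which covers $G_2 \to G$. So Proposition \ref{prop:relation}, with all $w_i=0$, gives for each $v \in V$ a $\Z G_2$-homomorphism $\Ker(\pi L' \to G_2)^{\ab} \to V$ with $r_m \mapsto \Delta_mv$ and $r_n \mapsto \Delta_nv$. By \eqref{eq:identity}, we get that
\[ \lambda(b,S_m)\Delta_m+\lambda(b,S_n)\Delta_n=0 \]
on $V$ for all $b \in \pi_2(Z)$. By Lemma \ref{lemma:admissible}, the same holds for $V^*$ and its operators $\Delta_m^*$, $\Delta_n^*$. Let $\nabla_i : V \to V$ be the transpose of $\Delta_i^*$. Transposing gives $\nabla_m\lambda(S_m,b)+\nabla_n\lambda(S_n,b)=0$ on $V$. These two equations say that
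\begin{align}
\{S_m,\Delta_mv\}+\{S_n,\Delta_nv\} &= 0 \quad \text{for all } v \in V, \label{eq:sub} \\
\nabla_mf(S_m)+\nabla_nf(S_n) &= 0 \quad \text{for all } f \in \cN. \label{eq:quot}
\end{align}

Consider the submodules
\[ \cN_1=\{\{S_n,v\} : v \in V\} \ \subseteq \ \cN_2=\{f \in \cN : f(S_n)=0\} \ \subseteq \ \cN. \]
By \eqref{eq:sub} and \eqref{eq:quot}, they are unchanged if $S_n$ is replaced by $S_m$. So they are preserved by $\psi$. The two connected sum decompositions give isomorphisms
\[ V \cong \cN_1, \qquad \cN_2/\cN_1 \cong \cN(X_m), \qquad \cN/\cN_2 \cong V, \]
where the first is $v \mapsto \{S_n,v\}$ and the last is $f \mapsto f(S_m)$. We take these in turn. Note that $\deg(\rho_\zeta(g))=0$, since $t$ generates $G^{\ab}$ and $\rho_\zeta(t)$ has finite order.

On $\cN_1$, equation \eqref{eq:sub} shows that $\psi$ sends $\{S_n,v\}$ to
\[ \{gS_m,v\}=\{S_m,g^{-1}v\}=-\{S_n,\Delta_n\Delta_m^{-1}g^{-1}v\}. \]
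This has degree $(n-m)\deg(s|_{V_2})$.

The module $\cN(X_m)$ is free of rank at most $2k$. If $X_m=E(K_m \# T_k)$, this follows from Corollary \ref{cor:N=0}, together with Lemma \ref{lemma:N} (iii) when $k \ge 1$. If $X_m=M(K_m)$, then $\cN(X_m)=0$ since $\pi_2(E(K_m)) \to \pi_2(M(K_m))$ is surjective. As $2k<j$, the action on $\cN_2/\cN_1$ has degree zero by Lemma \ref{lemma:degree} (ii).

On $\cN/\cN_2$, equation \eqref{eq:quot} gives
\[ (f \circ \psi_*^{-1})(S_m)=g^{-1}f(S_n)=-g^{-1}\nabla_n^{-1}\nabla_mf(S_m). \]
Now $(V^*)_2$ is the dual of $V_4$, and $s$ acts on it by the transpose of $s^{-1}|_{V_4}$. Hence $\nabla_i$ is conjugate to $\id \oplus (s^{-i}|_{V_4})$, and the action has degree $(n-m)\deg(s|_{V_4})$.

Adding the three contributions and applying Proposition \ref{prop:torsion}, we get that
\[ \deg((\rho_\zeta)_*\tau)=(n-m)d_\zeta \qquad \text{for } \zeta=1,2. \]
By Lemma \ref{lemma:compare}, this implies that $-2(n-m)=n-m$ in $\Q_2$, which is a contradiction.
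\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Fix $m$ and, for each $n$ for which one exists, choose a homotopy equivalence $h_n : (X_m,\partial X_m) \to (X_n,\partial X_n)$. It has a degree in $\{\pm1\}$ and a class in the image of $\Aut(G_2) \to \Out(G)$, which is finite by Proposition \ref{prop:aut} (i). If $h_n$ and $h_{n'}$ have the same degree and class, then Theorem \ref{thm:polarised}, applied to $h_{n'} \circ h_n^{-1}$, shows that $n=n'$. So each homotopy type of pairs occurs for only finitely many $n$, and we can pass to an infinite subfamily in which no two members are homotopy equivalent.

For $X_n=E(K_n \# T_k)$, this gives part (iii) of Theorem \ref{thm:A}, and parts (i) and (ii) are Proposition \ref{prop:stable}. For $X_n=M(K_n)$, each $X_n$ has the homology of $S^1 \times S^3$, and we saw above that $X_m \# (S^2 \times S^2) \cong X_n \# (S^2 \times S^2)$. This gives Theorem \ref{thm:B}.
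\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Apply Theorem \ref{thm:A} with $k=g$, and consider the surfaces $K_n \# T_g$. They are pairwise inequivalent by (iii). Adding an unknotted torus inside one sheet of a diagram changes neither the sheets, the double curves nor the triple points. So it preserves the knot quandle and the fundamental class (see \cite[Section 4.1]{Ta07}), and the result follows from (i).
\end{proof}

\end{document}
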